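# Cycles of Permutations Weighted by Local Statistics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Each moment of a local permutation statistic on a conjugacy class depends only on the short cycles. We determine how long cycles enter when the statistic is exponentiated to give a Gibbs measure.

First, we show that a random permutation of $[n]$ has Poisson–Dirichlet cycle lengths whenever adjacent transpositions change its log-probability by $o(n^{-1/2})$. This threshold is sharp. Second, we find the scaling limit of the cycles at and beyond the threshold for permutations confined to a band around the diagonal. The limit is a random gluing of paths, and it depends on the model only through the variance of one displacement. The models covered include the Mallows measure and a family of spatial random permutations. In the localized regime, the rescaled length of a typical cycle has Laplace transform $1-I_1(2\sqrt\lambda)^2/I_0(2\sqrt\lambda)^2$.

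## 1. Introduction

### 1.1. Overview

There are two ways to compare a permutation statistic with the cycle type. One can fix the cycle type and study the statistic, or weight by the statistic and study the cycle type.

Hamaker and Rhoades [HR] develop the first. A function $\mathrm{stat}:\mathfrak S_n\to\mathbb R$ is *$k$-local* if it is a polynomial of degree at most $k$ in the indicators of the events $w(i)=j$. Let $R$ be the operator that averages over conjugacy classes $K_\lambda$. They show that $R\,\mathrm{stat}^d$ depends only on the cycles of length at most $dk$. They also ask for a theory that covers measures which are not conjugacy invariant [HR, §9.8].

The generating function of their moments leads to the second point of view. Under the Gibbs measure $\mathbb P_\beta(w)\propto e^{\beta\,\mathrm{stat}(w)}$ we have
$$\mathbb P_\beta(K_\lambda)\ \propto\ |K_\lambda|\cdot R\big(e^{\beta\,\mathrm{stat}}\big)(\lambda).$$
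Each Taylor coefficient of $R\,e^{\beta\,\mathrm{stat}}$ ignores long cycles. Their sum cannot, since a strong weight may hold the permutation near the identity. We locate the point at which the long cycles change, and describe what replaces them.

**Example 1.1.** The *Mallows measure* gives $w\in\mathfrak S_n$ probability proportional to $q^{\mathrm{inv}(w)}$. Let $n\to\infty$ and $q\uparrow1$ at any relative rate, and put
$$\xi=\frac{\pi^2}{6(1-q)^2}.$$
Our results show that any two distinct points $v,v'$ lie on the same cycle with probability
$$\tfrac12\,e^{-|v-v'|/\xi}+o(1).$$
If $n\ll\xi$, this is the value $\frac12$ of the uniform measure. If $n\gg\xi$, the cycle through a typical point has length asymptotic in law to $\xi\mathsf L$, where $\mathsf L$ is an explicit random variable of mean one. The same statements hold for the weight $\exp(-\sum_i|w(i)-i|/W)$, with $\xi=W^2$.

### 1.2. Smooth Measures and the Poisson–Dirichlet Law

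Fix a constant $\kappa>0$ and write $s_i=(i\ \ i{+}1)$.

**Definition 1.2.** Let $W$ be a positive integer. A random permutation $\sigma\in\mathfrak S_n$ is *$W$-smooth* if
$$\mathbb P(\sigma=ws_i)\le e^{\kappa/W}\,\mathbb P(\sigma=w)\qquad\text{for all }w\text{ and }i.$$

For $S\subseteq[n]$, the *induced permutation* $\sigma_S$ sends $v\in S$ to the next element of $S$ on its cycle. When $|S|=k$ we identify $S$ with $[k]$ in increasing order.

**Theorem 1.3.** *If $\sigma$ is $W$-smooth and $|S|=k$, then the total variation distance from $\sigma_S$ to a uniform element of $\mathfrak S_k$ is at most*
$$Ck^2\big(n/W^2+W^{-1/3}\big),$$
*where $C$ depends only on $\kappa$. Consequently, if $n\to\infty$ and $W/\sqrt n\to\infty$, the ordered cycle lengths of $\sigma$, divided by $n$, converge in distribution to the Poisson–Dirichlet law $\mathrm{PD}(1)$.*

For instance, let $\mathrm{stat}$ be a linear combination of classical pattern counts of size at most $k$, where $k\ge2$. An adjacent transposition changes it by $O(n^{k-2})$. Hence $\mathbb P_\beta$ has $\mathrm{PD}(1)$ cycles whenever $\beta=o(n^{3/2-k})$. This range contains the large deviation scale $\beta\asymp n^{1-k}$ of [KKRW], and the limiting permuton need not be unique. Example 1.1 shows that the condition $W\gg\sqrt n$ cannot be weakened. Corollary 3.5 gives a version for lattices of any dimension.

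### 1.3. Band Permutations and Their Scaling Limit

We now describe the limit at and beyond the threshold. The graph of a partial permutation is a union of cycles and directed paths. Each path runs from a *start* to an *end*.

**Definition 1.4.** Let $x_1,\dots,x_k$ be real numbers. The *gluing process* $\Psi(x)$ is a Markov process on partial permutations of $[k]$ that has no edges before time $\min_i x_i$. At time $x$, an edge $i\to j$ is added at rate $1$ for every end $i$ and every start $j$ with $x_i,x_j\le x$. The permutation obtained as $x\to\infty$ is denoted $\Gamma(x_1,\dots,x_k)$.

For example, $\Gamma(x_1,x_2)$ is a transposition with probability $\frac12e^{-|x_1-x_2|}$. In general, two paths merge at rate $2$ and each path closes at rate $1$. This is Kingman's coalescent with mutation, sampled at several times. One may therefore picture the cycles as the alleles of the Ethier–Kurtz diffusion [EK] with parameter $\theta=1$, with position in $[n]$ playing the role of time. We do not use this interpretation.

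**Definition 1.5.** Let $\rho$ be a positive probability density on $\mathbb R$ with mean $0$ and variance $s^2<\infty$. A sequence of random permutations $\sigma\in\mathfrak S_n$, together with integers $W\to\infty$, is a *band sequence with profile $\rho$* if the following hold.

* **(B1)** Both $\sigma$ and $\sigma^{-1}$ are $W$-smooth.
* **(B2)** There are $p>2$ and $C$ such that $\mathbb E|\sigma^{\pm1}(i)-i|^p\le CW^p$ for all $i$.
* **(B3)** Whenever $t/W\to\infty$ and $(n-t)/W\to\infty$, the measure
$$\mu_t=\frac1W\sum_i\delta_{\left(\frac{i-t}W,\ \frac{\sigma(i)-t}W\right)}$$
converges vaguely in probability to $\rho(y-x)\,dx\,dy$.

The *localization length* of the sequence is $\xi=s^2W^2/2$.

Conditions (B2) and (B3) concern only the scale $W$. Our main theorem derives from them the cycle structure at the scale $W^2$.

**Theorem 1.6.** *Let $\sigma$ be a band sequence. Let $S=\{v_1<\dots<v_k\}\subseteq[n]$, where $k$ is fixed and $(v_i-v_1)/\xi\to x_i<\infty$. Then $\sigma_S$ converges in distribution to $\Gamma(x_1,\dots,x_k)$.*

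No relation between $n$ and $W$ is assumed, and the points may be near the ends of $[n]$.

**Theorem 1.7.** *The following are band sequences.*

1. *The Mallows measure with $q\uparrow1$. Here $W=\lceil1/\log(1/q)\rceil$ and $\rho(x)=e^x/(1+e^x)^2$, so $s^2=\pi^2/3$.*
2. *The measure $\mathbb P(w)\propto\prod_i a\big((w(i)-i)/W\big)$ with $W\to\infty$. Here $a$ is any even, positive definite probability density such that $\log a$ is Lipschitz and $\int|x|^pa<\infty$ for some $p>2$. The profile is $\rho=a$.*

The second family contains $a(x)=\frac12e^{-|x|}$, and also $a(x)\propto(1+x^2)^{-b}$ for $b>3/2$. Let $I_0,I_1$ be the modified Bessel functions.

**Theorem 1.8.** *Let $\sigma$ be a band sequence.*

1. *Suppose $n/\xi\to\tau\in(0,\infty)$. The ordered cycle lengths, divided by $n$, converge in distribution to a sequence $(\ell_i)$ whose law depends only on $\tau$. A sample of size $k$ from $(\ell_i)$ is distributed as the cycle partition of $\Gamma(\tau U_1,\dots,\tau U_k)$, where the $U_i$ are independent and uniform on $[0,1]$. In particular,*
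$$\mathbb E\sum_i\ell_i^2=\frac{\tau-1+e^{-\tau}}{\tau^2}.$$
2. *Suppose $\min(v,n-v)/\xi\to\infty$, and let $\mathcal C$ be the cycle through $v$. Each of $(\max\mathcal C-v)/\xi$ and $(v-\min\mathcal C)/\xi$ converges in distribution to an exponential variable of mean one. Moreover, $|\mathcal C|/\xi$ converges in distribution to the variable $\mathsf L$ with*
$$\mathbb E\,e^{-\lambda\mathsf L}=1-\left(\frac{I_1(2\sqrt\lambda)}{I_0(2\sqrt\lambda)}\right)^2.$$

### 1.4. Prior Work

The closest work is that of Gladkich and Peled [GP] on the Mallows measure. They determine the expected length and diameter of a cycle up to constant factors, and they prove the $\mathrm{PD}(1)$ limit when $(1-q)^{-2}\gg n$. The Mallows case of the last assertion of Theorem 1.3 is therefore theirs. So is the idea of exposing the permutation along its diagonal while following its open paths. Their estimates do not identify a limit when $(1-q)^{-2}=O(n)$.

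Short cycles are treated by Mukherjee [M] when $1-q\asymp1/n$, and by He, Müller and Verstraaten [HMV] when $q$ is fixed.

Fyodorov and Muirhead [FM] study the weight $\exp(-\sum_i|w(i)-i|/W)$ as an analogue of a random band matrix and establish its band structure. Our use of positive definiteness in Section 5.2 is suggested by their Gaussian representation of the permanent.

Poisson–Dirichlet limits are known for random transpositions [Sch] and for annealed spatial permutations [BU, EP]. Those measures are conjugacy invariant.

We know of no earlier determination of the critical or localized limit for any of the models in Theorem 1.7.

### Outline

**Section 2** collects background. **Section 3** bounds the rate at which marked paths are joined and proves Theorem 1.3. **Section 4** computes this rate exactly and proves Theorems 1.6 and 1.8. **Section 5** proves Theorem 1.7. **Section 6** lists open problems.

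## 2. Background

Throughout, $C$ denotes a constant that depends only on the constants in the hypotheses. Intervals such as $(t,t']$ are intervals of integers in $[n]$, except when they describe a rescaled limit.

### 2.1. Partial permutations

We identify a partial permutation $G$ of $[n]$ with its graph, and we count an isolated vertex as a path. A *uniform completion* of $G$ joins the ends of the paths to the starts by a uniformly random bijection. Suppose $G$ has $r$ paths, of sizes $\mu$, and cycles of sizes $\nu$. In the notation of [HR], the cycle index of the uniform completion is $p_\nu\,\vec p_\mu/r!$.

For $S\subseteq[n]$, let $G_S$ be the partial permutation of $S$ with an edge $v\to v'$ whenever $G$ has a directed walk of positive length from $v$ to $v'$ with no interior vertex in $S$. The paths of $G_S$ correspond to the paths of $G$ that meet $S$. A uniform permutation of a set induces a uniform permutation of any subset, which gives the following.

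**Observation 2.1.** *If $\sigma$ is a uniform completion of $G$, then $\sigma_S$ is a uniform completion of $G_S$.*

### 2.2. Sampling from cycles

Choose $k$ independent uniform points of $[n]$ and partition them according to the cycles of $\sigma$.

**Theorem 2.2** (Kingman [K]; see [P, Ch. 2]). *Let $n\to\infty$. Suppose this partition converges in distribution for every $k$. Then the ordered cycle lengths, divided by $n$, converge in distribution coordinatewise. The limit is the unique random mass partition whose samples have the limiting laws. If these are the laws of the cycle partitions of uniform permutations, the limit is $\mathrm{PD}(1)$.*

### 2.3. Ladder heights

Consider a random walk whose steps have a density $\rho$ with mean $0$ and variance $s^2<\infty$. Its *records* are its successive strict maxima. Let $m_+$ be the mean difference between consecutive records. Define $m_-$ in the same way for the step density $\rho(-x)$. The following are Spitzer's formula and the renewal theorem [F, Chs. XI, XII, XVIII].

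**Theorem 2.3.** *We have $m_+m_-=s^2/2$. Moreover, let the starting point tend to $-\infty$.*

* *The expected number of records in $(0,1]$ tends to $1/m_+$.*
* *The probability that the first entry into $[0,\infty)$ lies in $[0,\varepsilon)$ tends to a limit $g_+(\varepsilon)$, and $g_+(\varepsilon)/\varepsilon\to1/m_+$ as $\varepsilon\to0$.*

We write $g_-$ for the corresponding function for $\rho(-x)$. The records form a renewal process. Hence the number of records in $(0,1]$ has a second moment that is bounded uniformly in the starting point.

### 2.4. Permanents

**Theorem 2.4** (Marcus–Newman [MN]). *If $A$ is positive semidefinite and $|I|=|J|$, then*
$$|\operatorname{per}A[I,J]|^2\le\operatorname{per}A[I,I]\,\operatorname{per}A[J,J].$$

## 3. Smooth Measures

We reveal a permutation one position at a time and follow the paths through finitely many marked points. These paths are rarely joined until the last few positions, where the gluing is almost uniform.

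The transposition $(i\ j)$ is a product of fewer than $2|i-j|$ adjacent transpositions. Hence a $W$-smooth permutation satisfies
$$\mathbb P\big(\sigma=w\,(i\ j)\big)\le e^{2\kappa|i-j|/W}\,\mathbb P(\sigma=w).\tag{3.1}$$
Lemmas 3.1–3.3 use only the consequence
$$\mathbb P\big(\sigma=w\,(i\ j)\big)\le C\,\mathbb P(\sigma=w)\qquad\text{for }|i-j|\le W.\tag{3.2}$$

### 3.1. Exposing edges

Let $G_t$ be the partial permutation with edges $i\to\sigma(i)$ for $i\le t$, and let $\mathcal F_t$ be the information it carries. The ends of its paths are $t+1,\dots,n$. At *step $r$* we pass from $G_{r-1}$ to $G_r$. This joins the path ending at $r$ to the path starting at $\sigma(r)$. Put
$$W_r=\min(W,\,n-r+1).$$

**Lemma 3.1.** *For every $\mathcal F_{r-1}$-measurable set $B\subseteq[n]$,*
$$\mathbb P(\sigma(r)\in B\mid\mathcal F_{r-1})\le\frac C{W_r}\,\mathbb E\big[\#\{r\le i<r+W_r:\sigma(i)\in B\}\bigm|\mathcal F_{r-1}\big]\le\frac{C|B|}{W_r}.$$

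*Proof.* For $r\le i<r+W_r$, right multiplication by $(r\ i)$ preserves $G_{r-1}$ and exchanges $\sigma(r)$ with $\sigma(i)$. Apply (3.2) and average over $i$. ∎

### 3.2. Records

The *records of $v$* are the successive strict maxima of the orbit $v,\sigma(v),\sigma^2(v),\dots$, beginning with $v$. Equivalently, $r\ge v$ is a record of $v$ exactly when $v$ lies on the path of $G_{r-1}$ that ends at $r$. In particular, this event belongs to $\mathcal F_{r-1}$. The next record, if there is one, is the end of the path of $G_{r-1}$ that starts at $\sigma(r)$.

Let $N_v(J)$ be the number of records of $v$ in $J$.

**Lemma 3.2.** *If $J$ is an interval with $|J|\le W_{\max J}$, then $\mathbb E\,N_v(J)^\gamma\le C_\gamma$ for every $\gamma\ge1$.*

*Proof.* Put $m=W_{\max J}$ and $d=\max(1,\lfloor m/2C\rfloor)$, with $C$ as in Lemma 3.1. Divide $J$ into a bounded number of intervals of length at most $d$.

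Suppose $r$ is a record in one of them. The next record lies in the same interval only if $\sigma(r)$ starts one of the $d-1$ paths ending in $(r,r+d)$. By Lemma 3.1 this has conditional probability at most $\frac12$. So the number of records in each interval has geometric tails. ∎

Fix $S\subseteq[n]$ with $|S|=k$ and put
$$\varphi_t=(G_t)_S.$$
This partial permutation has no edges for $t<\min S$. It gains at most one edge per step, and $\varphi_n=\sigma_S$.

An edge can be gained at step $r$ only if $r$ is a record of some $v\in S$ and $\sigma(r)$ starts one of the at most $k$ paths meeting $S$. Lemma 3.1 therefore gives
$$\mathbb P(\varphi_r\ne\varphi_{r-1}\mid\mathcal F_{r-1})\le\frac{Ck}{W_r}\sum_{v\in S}\mathbf 1\{r\text{ is a record of }v\}.\tag{3.3}$$

**Lemma 3.3.** *For $0\le t<t'\le n$,*
$$\mathbb P(\varphi_t\ne\varphi_{t'})\le Ck^2\Big(\frac{t'-t}{W^2}+\frac1{W_{t'}}\Big).$$

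*Proof.* Working from right to left, divide $(t,t']$ into intervals $J$ with $|J|=W_{\max J}$. The leftmost interval may be shorter. By (3.3) and Lemma 3.2, each interval contributes at most $Ck^2/W_{\max J}$.

The numbers $W_{\max J}$ begin at $W_{t'}$ and double until they reach $W$. At most $1+(t'-t)/W$ of them equal $W$. Summing gives the bound. ∎

### 3.3. The delocalized regime

**Proposition 3.4.** *Let $\sigma$ be $W$-smooth and let $0\le t\le n$. The law of $\sigma_S$ is within total variation distance*
$$Ck^2\big((n-t)/W^2+W^{-1/3}\big)$$
*of the law of a uniform completion of $\varphi_t$.*

*Proof.* Put $K=\lfloor W^{1/3}\rfloor$ and $t'=\max(t,n-K)$. By Lemma 3.3, we have $\varphi_t=\varphi_{t'}$ outside an event whose probability is of the stated order.

Any two completions of $G_{t'}$ differ by at most $K^2$ adjacent transpositions on the right. Their probabilities thus have ratio at most $e^{\kappa K^2/W}$. Given $\mathcal F_{t'}$, the permutation $\sigma$ is therefore within distance $CW^{-1/3}$ of a uniform completion of $G_{t'}$. Now apply Observation 2.1. ∎

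*Proof of Theorem 1.3.* Take $t=0$ in Proposition 3.4, and then apply Theorem 2.2. ∎

The same argument gives macroscopic cycles in any dimension.

**Corollary 3.5.** *Let $\sigma$ be a random permutation of $[L]^d$, and let $M\le L$ be a positive integer. Suppose that*
$$\mathbb P\big(\sigma=w\,(x\ y)\big)\le e^{\kappa|x-y|/M}\,\mathbb P(\sigma=w)$$
*for all $w,x,y$. If $L\to\infty$ and $M/L^{1/(d+1)}\to\infty$, then the ordered cycle lengths, divided by $L^d$, converge in distribution to $\mathrm{PD}(1)$.*

*Proof.* Fix a set $S$ of size $k$. Tile $[L]^d$ by boxes with sides between $M$ and $2M$. Choose a connected family of $O(kL/M)$ boxes whose union $T$ contains $S$.

List these boxes so that consecutive ones are at distance $O(M)$. To do so, traverse a spanning tree depth first, listing boxes of even depth on entry and boxes of odd depth on exit. Order the points of $T$ box by box, with the last $K=\lfloor M^{1/3}\rfloor$ points forming a line segment.

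For $x,y\in T$ we have $(w\,(x\ y))_T=w_T\,(x\ y)$. Thus $\sigma_T$ inherits the hypothesis, and it satisfies (3.2) with $W=M^d$. Permuting the last $K$ points changes probabilities by a factor of at most $e^{\kappa K^2/M}$.

The proof of Proposition 3.4 now shows that $\sigma_S=(\sigma_T)_S$ is within distance
$$Ck^2\big(kL/M^{d+1}+M^{-1/3}\big)$$
of uniform. Theorem 2.2 completes the proof. ∎

## 4. The Scaling Limit

In this section $\sigma$ is a band sequence. An edge $v\to v'$ appears in $\varphi$ at a step $r>\max S$ when $r$ is a record both of the forward orbit of $v$ and of the backward orbit of $v'$. Locally these orbits are independent random walks, with record densities $1/(m_+W)$ and $1/(m_-W)$. By Spitzer's formula the product of these densities is $1/\xi$.

The difficulty is that an orbit has of order $W$ records before it is joined to anything, and its excursions between them can be very long. We must show that this history has no local effect.

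### 4.1. Overshoots

**Lemma 4.1.** *There is $c>0$ with the following property. If $v\le z\le n-W$ and $b\ge2$, then the probability that the forward orbit of $v$ first enters $(z,n]$ at a point beyond $z+bW$ is at most $Cb^{-c}$. The same holds for the backward orbit.*

*Proof.* Put $Y(x)=\#\{i\le x:\sigma(i)>z+bW\}$. The event requires a record $r\le z$ of $v$ such that $\sigma(r)$ starts a path of $G_{r-1}$ ending beyond $z+bW$.

Such a path is either a single vertex beyond $z+bW$, or its last edge is counted by $Y(r-1)$. By the first inequality of Lemma 3.1, the conditional probability of choosing such a path is at most
$$\frac CW\,\mathbb E\big[Y(r-1+W)\mid\mathcal F_{r-1}\big].$$
Let $J_l=(z-(l+1)W,\ z-lW]$. Summing over $r$ bounds the probability in the lemma by
$$\frac CW\sum_{l\ge0}\mathbb E\big[N_v(J_l)\,Y(z-lW+W)\big].$$

Choose $1<\gamma<p/2$. By the inequalities of Minkowski and Markov together with (B2),
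$$\|Y(z-lW+W)\|_\gamma\le C\sum_{i\le z-lW+W}\Big(\frac W{z+bW-i}\Big)^{p/\gamma}\le CW(b+l-1)^{1-p/\gamma}.$$
Hölder's inequality and Lemma 3.2 now give the bound $Cb^{2-p/\gamma}$. For the backward orbit, apply this argument to $\sigma^{-1}$. ∎

### 4.2. Fresh steps

Let $\mathcal S_t$ be the information carried by the edges $i\to\sigma(i)$ with both $i\le t$ and $\sigma(i)\le t$. A *query* reveals the outgoing edge or the incoming edge of one vertex.

**Lemma 4.2.** *Fix $K$ and $Q$, and suppose $t/W\to\infty$ and $(n-t)/W\to\infty$. Let $\mathcal G$ be generated by $\mathcal S_t$ and at most $Q$ adaptively chosen queries. Let $i\in(t,t+KW]$ be a $\mathcal G$-measurable vertex whose outgoing edge has not been revealed.*

*Then the conditional law of $(\sigma(i)-i)/W$ given $\mathcal G$ converges weakly, in probability, to $\rho$. If instead the incoming edge of $i$ has not been revealed, the conditional law of $(\sigma^{-1}(i)-i)/W$ converges in the same sense to $\rho(-x)$.*

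*Proof.* Let $f$ be bounded and Lipschitz, and fix $\eta\in(0,1)$. Let $F_j$ be the average of $f\big((\sigma(i')-i')/W\big)$ over $j<i'\le j+\eta W$.

The mass that $\mu_t$ gives to a vertical strip converges to the width of the strip, so no mass escapes in (B3). Hence $F_j\to\int f\rho$ in probability for $j=t+\lfloor xW\rfloor$ and each fixed $x$. Since $|F_{j+1}-F_j|=O(1/(\eta W))$, we obtain
$$\mathbb E\max_{t<j\le t+KW}\Big|F_j-\int f\rho\Big|\longrightarrow0.\tag{4.1}$$

Let $i'\in(i,i+\eta W]$ be a vertex whose outgoing edge has not been revealed. This excludes at most $Q$ vertices. Both $i$ and $i'$ exceed $t$, so right multiplication by $(i\ i')$ preserves the current atom of $\mathcal G$. By (3.1),
$$\mathbb E\Big[f\Big(\frac{\sigma(i)-i}W\Big)\Bigm|\mathcal G\Big]=\mathbb E\Big[f\Big(\frac{\sigma(i')-i'}W\Big)\Bigm|\mathcal G\Big]+O(\eta).$$
Average over $i'$, use (4.1), and let $\eta\to0$. The second statement is the first one applied to $\sigma^{-1}$. ∎

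### 4.3. The gluing rate

**Proposition 4.3.** *Let $|S|=k$ be fixed, and suppose $(u-\max S)/W\to\infty$ and $(n-u)/W\to\infty$. Let $\alpha$ be a partial permutation of $[k]$, and let $e$ be an edge from an end of $\alpha$ to a start of $\alpha$. Then*
$$\mathbb P(\varphi_u=\alpha,\ \varphi_{u+W}=\alpha\cup e)=\frac W\xi\,\big(\mathbb P(\varphi_u=\alpha)+o(1)\big).$$
*Moreover, the probability that $\varphi$ gains two or more edges during $(u,u+W]$ is $o(1/W)$.*

*Proof.* Write $e$ as $v\to v'$ with $v,v'\in S$. Fix $\varepsilon\in(0,1)$ and integers $4\le L<K$. Put
$$t=u-KW,\qquad z=u-LW,\qquad u'=u+2W,\qquad h=\lceil\varepsilon W\rceil,\qquad J=(u,u+W].$$
Define the events
$$A=\{\varphi_t=\alpha\},\qquad D=\{\varphi_t\ne\varphi_{u'}\}.$$
For large $n$ we have $S\subseteq[t]$, so $A$ is measurable with respect to $\mathcal S_t$. By Lemma 3.3, $\mathbb P(D)=o(1)$.

**Step 1: one change at a time.** Consider the event that $\varphi$ changes at a step of $J$ after having already changed since time $t$. By (3.3), Lemma 3.2 and the Cauchy–Schwarz inequality, its probability is at most
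$$\frac{Ck}W\sum_{x\in S}\mathbb E\big[N_x(J)\mathbf 1_D\big]=o(1/W).$$
This proves the last assertion of the proposition. Since $W/\xi=2/(s^2W)$, it also reduces the first assertion to
$$W\,\mathbb P(A,\ e\text{ is added during }J)=\frac2{s^2}\,\mathbb P(A)+o(1).\tag{4.2}$$

**Step 2: replacing coincidences by near coincidences.** For $r\in J$, let $E_r\in\mathcal F_{r-1}$ be the event that both of the following hold in $G_{r-1}$:

* $v$ is the last vertex of $S$ on the path ending at $r$;
* $v'$ is the first vertex of $S$ on some path.

On $E_r$, let $b_r$ be the start of the latter path. The edge $e$ is added at step $r$ exactly when $E_r$ occurs and $\sigma(r)=b_r$.

Swap position $r$ with each position in $[r,r+h)$ and use (3.1). This gives
$$\mathbb P(A,E_r,\ \sigma(r)=b_r)=\frac{e^{O(\varepsilon)}}h\,\mathbb P\big(A,E_r,\ r\le\sigma^{-1}(b_r)<r+h\big).$$
Here $\sigma^{-1}(b_r)$ is the first point of $[r,n]$ on the backward orbit of $v'$. On $A\setminus D$, the event $E_r$ occurs exactly when $r$ is a record of $v$.

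Let $Z$ be the number of records $r\in J$ of $v$ for which the backward orbit of $v'$ first enters $[r,n]$ inside $[r,r+h)$. Both $Z$ and $\sum_{r\in J}\mathbf 1_{E_r}$ are at most $N_v(J)$. So the event $D$ contributes $o(1)$ to their expectations, and
$$W\,\mathbb P(A,\ e\text{ is added during }J)=\frac{e^{O(\varepsilon)}}\varepsilon\,\mathbb E[\mathbf 1_AZ]+o(1).\tag{4.3}$$

**Step 3: exploring the orbits.** Condition on $\mathcal S_t$. Explore the forward orbit of $v$ and then the backward orbit of $v'$, each until it first exceeds $u'$. Query every edge that is not already known from $\mathcal S_t$. A completed exploration determines $Z$.

Abandon the exploration if an orbit reaches $S$ or needs an edge that was queried earlier. In the second case the backward orbit has joined the explored part of the forward orbit, and so leads back to $v$. On $A$, either case produces a new edge of $\varphi$ by time $u'$. Thus abandonment on $A$ has probability $o(1)$.

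Each visit to $(t,u']$ is followed by a fresh query, and at most one other query occurs between consecutive visits. By Lemma 4.2, each visit is followed by a jump beyond $u'$ with conditional probability bounded below, up to an error that tends to zero in probability. The bound is positive because $\rho>0$. Hence the number of queries is tight, and we may apply Lemma 4.2 to all of them in turn.

Measure positions from $u$ in units of $W$. Let $y_+$ and $y_-$ be the rescaled positions at which the two orbits first exceed $z$. Lemma 4.2 gives the following description of any subsequential limit, on the event $A$.

* Given $y_+$, the forward orbit continues from $y_+$ as a random walk with step density $\rho$.
* Given $y_+$, this walk, and $y_-$, the backward orbit continues from $y_-$ as a random walk with step density $\rho(-x)$.

Each description is valid until the walk leaves $(-K,2]$.

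**Step 4: counting records.** We discard two events.

* One of $y_\pm$ exceeds $-L/2$. By Lemma 4.1 this has probability at most $CL^{-c}$.
* Both of $y_\pm$ lie in $[-L,-L/2]$, but one of the walks falls below $-K$ before it exceeds $2$. For fixed $L$, this probability tends to $0$ as $K\to\infty$.

Away from these events, $Z$ is an almost surely continuous function of the two walks, because their steps have densities. The variable $Z\le N_v(J)$ is bounded in $L^2$, and so is its counterpart for the limiting walks. We may therefore pass to the limit in $\mathbb E[\mathbf 1_AZ]$, with an error that vanishes together with the discarded probabilities.

Now apply Theorem 2.3, first to the backward walk conditionally on the forward walk, and then to the forward walk. As $L\to\infty$, each forward record in $(0,1]$ is counted with probability tending to $g_-(\varepsilon)$. The expected number of such records tends to $1/m_+$. Hence
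$$\mathbb E[\mathbf 1_AZ]-\frac{g_-(\varepsilon)}{m_+}\,\mathbb P(A)\longrightarrow0$$
when $n$, $K$ and $L$ tend to infinity in this order.

Finally, as $\varepsilon\to0$,
$$\frac{g_-(\varepsilon)}{\varepsilon\,m_+}\longrightarrow\frac1{m_+m_-}=\frac2{s^2}.$$
Together with (4.3), this proves (4.2) up to an error that can be made arbitrarily small by the choice of $\varepsilon$, $L$ and $K$. The statement of the proposition does not involve these parameters, so it follows. ∎

### 4.4. Convergence to the gluing process

**Proposition 4.4.** *In the setting of Theorem 1.6, let $0\le x<\liminf\,(n-v_1)/\xi$. Then $\varphi_{v_1+\lfloor x\xi\rfloor}$ converges in distribution to $\Psi(x)$.*

*Proof.* Fix $\varepsilon>0$ and remove from $[0,x]$ the $\varepsilon$-neighborhoods of the $x_i$. The probability that $\Psi$ changes on the removed set is $O(\varepsilon)$. By Lemma 3.3, the probability that $\varphi$ changes at the corresponding steps is $O(\varepsilon)+o(1)$.

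Consider a remaining interval, and suppose $x_1,\dots,x_l$ lie to its left. By (B2), with probability $1-o(1)$ we have $\sigma^{-1}(v_j)>v_j-\varepsilon\xi/2$ for all $j>l$. On this event the vertices $v_{l+1},\dots,v_k$ are isolated in $G_t$ throughout the interval. There $\varphi_t$ agrees with the process defined by $\{v_1,\dots,v_l\}$, to which Proposition 4.3 applies. That proposition holds along every admissible sequence $u$, so it holds uniformly on the interval.

Let $\pi_u$ be the law of the latter process at time $u$. Let $\mathcal L$ be the generator of the gluing process when all of $1,\dots,l$ are available. Proposition 4.3 says that
$$\pi_{u+W}=\pi_u\Big(\mathrm{Id}+\frac W\xi\,\mathcal L\Big)+o(1/W).$$
The matrix in parentheses is stochastic for large $W$, so errors add. The interval contains $O(W)$ steps of length $W$. Hence the law evolves across it by the semigroup of $\mathcal L$, up to an error $o(1)$.

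Combine the intervals and let $\varepsilon\to0$. ∎

*Proof of Theorem 1.6.* Passing to a subsequence, assume that $(n-v_1)/\xi\to\tau\in[0,\infty]$. Once $x\ge x_k$, the process $\Psi$ adds uniformly chosen edges. So $\Gamma$ is a uniform completion of $\Psi(x)$ for every such $x$.

If $\tau=0$, all the $x_i$ vanish and $\Gamma$ is uniform. Apply Proposition 3.4 with $t=v_1-1$.

If $0<\tau<\infty$, apply Proposition 4.4 at $x=\tau-\varepsilon$, and apply Proposition 3.4 at the corresponding time. The law of $\sigma_S$ is then within $O(\varepsilon)+o(1)$ of a uniform completion of $\Psi(\tau-\varepsilon)$. We have $\Psi(\tau-\varepsilon)=\Psi(\tau)$ with probability $1-O(\varepsilon)$, and $\tau\ge x_k$. Let $\varepsilon\to0$.

If $\tau=\infty$, apply Proposition 4.4 and note that $\Psi(x)$ is a full permutation with probability tending to $1$ as $x\to\infty$. ∎

### 4.5. Cycle lengths

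*Proof of Theorem 1.8.* For (1), apply Theorem 1.6 to $k$ uniform points and use Theorem 2.2. The final formula is
$$\int_0^1\!\!\int_0^1\tfrac12e^{-\tau|x-y|}\,dx\,dy=\frac{\tau-1+e^{-\tau}}{\tau^2}.$$

For (2), first take $S=\{v\}$. Then $\max\mathcal C\le t$ exactly when $\varphi_t$ is a loop, so Proposition 4.4 gives the exponential law of $(\max\mathcal C-v)/\xi$. Conjugating by $i\mapsto n+1-i$ produces another band sequence with the same $\xi$. This gives the law of $(v-\min\mathcal C)/\xi$.

Let $c(x_0,\dots,x_k)$ be the probability that $\Gamma(x_0,\dots,x_k)$ is a single cycle. By Theorem 1.6, the $k$th moment of $|\mathcal C\cap[v-T\xi,v+T\xi]|/\xi$ converges to the integral of $c(0,x_1,\dots,x_k)$ over $[-T,T]^k$. The truncation alters $\mathcal C$ with probability at most $2e^{-T}+o(1)$. It therefore suffices to show that the numbers
$$M_k=\int_{\mathbb R^k}c(0,x_1,\dots,x_k)\,dx$$
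have the stated generating function. That function is analytic at $0$, so the moments will determine the law.

Order the points as $x_0<\dots<x_k$. A single cycle results only if no cycle closes before time $x_k$. Encode the law of the number of paths among the available points, on the event that no cycle has closed, by the polynomial
$$\sum_m\mathbb P(m\text{ paths and no cycle})\,y^m.$$
When there are $m$ paths, two of them merge at rate $m(m-1)$ and one closes at rate $m$. Between consecutive points the polynomial thus evolves by the operator
$$\mathcal A\,y^m=m(m-1)y^{m-1}-m^2y^m,\qquad\text{that is,}\qquad\mathcal A=y(1-y)\partial_y^2-y\,\partial_y.$$
Each new point multiplies the polynomial by $y$. At time $x_k$, a uniform completion of $m$ paths is a single cycle with probability $1/m=\int_0^1y^{m-1}dy$.

On polynomials vanishing at $0$, the operator $\mathcal A$ is triangular with eigenvalues $-m^2$. So integrating over one gap $x_l-x_{l-1}$ applies $-\mathcal A^{-1}$. Put $f_0=1$ and $f_l=-\mathcal A^{-1}(yf_{l-1})$. Summing over the $(k+1)!$ orders of the points gives
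$$M_k=(k+1)!\int_0^1f_k(y)\,dy.$$

The series $f=\sum_l(-\lambda)^lf_l$ satisfies
$$(1-y)f''-f'=\lambda f,\qquad f|_{y=0}=1.$$
The unique formal solution with polynomial coefficients is
$$f=\frac{I_0\big(2\sqrt{\lambda(1-y)}\big)}{I_0(2\sqrt\lambda)},\qquad\text{and}\qquad\int_0^1f\,dy=\frac{I_1(2\sqrt\lambda)}{\sqrt\lambda\,I_0(2\sqrt\lambda)}.$$
Using $I_0'=I_1$ and $(xI_1)'=xI_0$, we conclude that
$$\sum_{k\ge0}M_k\frac{(-\lambda)^k}{k!}=\frac d{d\lambda}\left(\frac{\sqrt\lambda\,I_1(2\sqrt\lambda)}{I_0(2\sqrt\lambda)}\right)=1-\left(\frac{I_1(2\sqrt\lambda)}{I_0(2\sqrt\lambda)}\right)^2.$$
The identity for the Laplace transform extends to all $\lambda\ge0$ by analyticity. ∎

In particular, $\mathbb E\,\mathsf L=1$ and $\mathbb E\,\mathsf L^2=2$.

## 5. Examples of Band Sequences

We verify Definition 1.5 for the two families of Theorem 1.7.

### 5.1. The Mallows measure

An adjacent transposition on either side changes $\mathrm{inv}$ by one, which gives (B1). Bhatnagar and Peled [BP] prove that $\mathbb P(|\sigma(i)-i|\ge d)\le2q^d$. The measure is invariant under inversion, so (B2) follows.

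Condition (B3) is the bulk form of Starr's limit theorem [St]. We include a proof based on the $q$-hypergeometric law, as in [SW]. Let $i=t+\lfloor xW\rfloor$ and $j=t+\lfloor yW\rfloor$ with $x\le y$, and put
$$H=\#\{l\le i:\sigma(l)>j\}.$$
The binary word recording which values exceed $j$ has probability proportional to $q^{\mathrm{inv}}$. Splitting this word after position $i$ gives
$$\mathbb P(H=h)\ \propto\ q^{h(j-i+h)}\binom ih_q\binom{n-i}{j-i+h}_q.$$
Therefore
$$\frac{\mathbb P(H=h+1)}{\mathbb P(H=h)}=\frac{q^{2h+1+j-i}\,(1-q^{i-h})(1-q^{n-j-h})}{(1-q^{h+1})(1-q^{j-i+h+1})}.$$
This ratio decreases in $h$. If $h/W\to\theta>0$, it tends to
$$\frac{b\,e^{-2\theta}}{(1-e^{-\theta})(1-b\,e^{-\theta})},\qquad b=e^{x-y}.$$
The limit is strictly decreasing in $\theta$ and equals $1$ at $\theta=\log(1+b)$. Hence $H/W\to\log(1+e^{x-y})$ in probability.

For $x>y$ we have $H=i-j+\#\{l\le j:\sigma^{-1}(l)>i\}$, and the same limit follows by inversion. Inclusion–exclusion then gives the limiting mass of every rectangle. The limiting density is
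$$-\partial_x\partial_y\log(1+e^{x-y})=\rho(y-x).$$
This proves Theorem 1.7(1). ∎

### 5.2. Positive definite kernels

Condition (B1) holds because $\log a$ is Lipschitz. We may assume $n\ge W$, since otherwise (B2) is trivial and (B3) imposes nothing.

**A pointwise bound.** The matrix $A=\big(a((j-i)/W)\big)_{i,j}$ is positive semidefinite. Let $I\subseteq[n]$ have size $m\le W/2$.

Condition on $\sigma$ fixing some points of $I$, and consider a further point $i\in I$. We may swap position $i$ with any of at least $W/2$ positions outside $I$ and within distance $W$. By (3.2), the conditional probability that $\sigma(i)=i$ is at most $C/W$. Thus
$$\frac{\operatorname{per}A[I^c,I^c]}{\operatorname{per}A}=a(0)^{-m}\,\mathbb P(\sigma\text{ fixes }I\text{ pointwise})\le(C/W)^m.$$
For distinct $i_1,\dots,i_m$, Theorem 2.4 now gives
$$\mathbb P\big(\sigma(i_l)=j_l\text{ for all }l\le m\big)\le\prod_{l=1}^m\frac CW\,a\Big(\frac{j_l-i_l}W\Big).\tag{5.1}$$
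The case $m=1$ proves (B2).

**The form of a local limit.** The measures $\mu_t$ are tight in the vague topology. Let $\mu$ be a subsequential limit in distribution. By (B2), both marginals of $\mu$ are Lebesgue measure.

By (5.1), for every open rectangle $B$ and every $m$,
$$\mathbb E\,\mu(B)^m\le\Big(C\iint_Ba(y-x)\,dx\,dy\Big)^m.$$
Letting $m\to\infty$ shows that the measure $\nu=\mu/a(y-x)$ almost surely has a bounded density.

Put $\nu_t=\mu_t/a(y-x)$. The quantity
$$\mathbb P(\sigma=w)\big/\big(A_{i,w(i)}A_{i',w(i')}\big)$$
is unchanged when $w$ is replaced by $w\,(i\ i')$. This replacement moves only mass $O(1/W)$ of $\mu_t$.

Let $\chi$ be continuous with compact support. Let $\Phi$ be a bounded Lipschitz function of finitely many integrals of such functions. It follows that
$$\mathbb E\Big[\Phi(\mu_t)\iint\big(\chi(x,y,x',y')-\chi(x,y',x',y)\big)\,d\nu_t(x,y)\,d\nu_t(x',y')\Big]\longrightarrow0.$$
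Hence $\nu\otimes\nu$ is almost surely invariant under exchanging $y$ and $y'$. This means that $\nu$ is a product measure. Write its density as $f(x)g(y)$, where $f$ and $g$ are bounded.

**Uniqueness.** The marginal conditions read
$$f\cdot(a*g)=1,\qquad g\cdot(a*f)=1.$$
So $f$ and $g$ are bounded below, and they may be taken to be continuous. Jensen's inequality gives
$$\frac1f=a*\frac1{a*f}\ge\frac1{a*a*f},$$
that is, $f\le a*a*f$.

Consequently $f$, evaluated along the random walk with step density $a*a$, is a bounded submartingale, and so it converges almost surely. This walk is centered and recurrent, and it visits every open interval infinitely often. Therefore $f$ is constant. Then $fg=1$, and $\mu=a(y-x)\,dx\,dy$.

This proves (B3) and completes the proof of Theorem 1.7. ∎

## 6. Concluding Remarks

### 6.1. Other kernels

Our use of (B1) excludes the Gaussian kernel and the indicator function of an interval. For these kernels the cost of a swap is not bounded uniformly.

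**Problem 6.1.** Prove Theorem 1.6 for every even probability density $a$ with sufficiently light tails.

### 6.2. Higher dimensions

Corollary 3.5 is sharp when $d=1$, but we do not expect it to be sharp when $d\ge2$. Its proof uses a single chain of boxes and gains nothing from the number of such chains. For $d\ge3$, numerical evidence [GLU] points to Poisson–Dirichlet cycles at a fixed range.

**Problem 6.2.** For $d\ge2$, replace the hypothesis $M\gg L^{1/(d+1)}$ of Corollary 3.5 by $M\ge L^\varepsilon$.

### 6.3. Individual conjugacy classes

Our theorems describe $R\,e^{\beta\,\mathrm{stat}}$ through the law of the long cycles. They do not evaluate it at a given cycle type.

**Problem 6.3.** Find the asymptotics of $R(q^{\mathrm{inv}})(\lambda)$ for individual partitions $\lambda$, such as $\lambda=(n)$, when $n(1-q)^2$ converges.

## References

[BP] N. Bhatnagar and R. Peled, *Lengths of monotone subsequences in a Mallows permutation*, Probab. Theory Related Fields 161 (2015).

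[BU] V. Betz and D. Ueltschi, *Spatial random permutations and Poisson–Dirichlet law of cycle lengths*, Electron. J. Probab. 16 (2011).

[EK] S. N. Ethier and T. G. Kurtz, *The infinitely-many-neutral-alleles diffusion model*, Adv. in Appl. Probab. 13 (1981).

[EP] D. Elboim and R. Peled, *Limit distributions for Euclidean random permutations*, Comm. Math. Phys. 369 (2019).

[F] W. Feller, *An Introduction to Probability Theory and Its Applications*, Vol. II, 2nd ed., Wiley, 1971.

[FM] Y. V. Fyodorov and S. Muirhead, *The band structure of a model of spatial random permutation*, Probab. Theory Related Fields 179 (2021).

[GLU] S. Grosskinsky, A. A. Lovisolo and D. Ueltschi, *Lattice permutations and Poisson–Dirichlet distribution of cycle lengths*, J. Stat. Phys. 146 (2012).

[GP] A. Gladkich and R. Peled, *On the cycle structure of Mallows permutations*, Ann. Probab. 46 (2018).

[HMV] J. He, T. Müller and T. W. Verstraaten, *Cycles in Mallows random permutations*, Random Structures Algorithms 63 (2023).

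[HR] Z. Hamaker and B. Rhoades, *Characters of local and regular permutation statistics*, arXiv preprint, 2022.

[K] J. F. C. Kingman, *The representation of partition structures*, J. London Math. Soc. 18 (1978).

[KKRW] R. Kenyon, D. Král', C. Radin and P. Winkler, *Permutations with fixed pattern densities*, Random Structures Algorithms 56 (2020).

[M] S. Mukherjee, *Fixed points and cycle structure of random permutations*, Electron. J. Probab. 21 (2016).

[MN] M. Marcus and M. Newman, *Inequalities for the permanent function*, Ann. of Math. 75 (1962).

[P] J. Pitman, *Combinatorial Stochastic Processes*, Lecture Notes in Math. 1875, Springer, 2006.

[Sch] O. Schramm, *Compositions of random transpositions*, Israel J. Math. 147 (2005).

[St] S. Starr, *Thermodynamic limit for the Mallows model on $S_n$*, J. Math. Phys. 50 (2009).

[SW] S. Starr and M. Walters, *Phase uniqueness for the Mallows measure on permutations*, J. Math. Phys. 59 (2018).
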